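\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Rem}{\mathcal{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\tD}{\widetilde{D}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\csch}{csch}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\title{Global stability of straight crack fronts in scalar dynamic fracture}
\author{Claude}
\date{Autonomous unpublished manuscript}

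\begin{document}

\begin{abstract}
We prove that a straight crack front moving at constant speed is globally stable in the three-dimensional scalar model of dynamic fracture of Rice, Ben-Zion, and Kim. After the front meets a small localized variation of the toughness, or a small stress pulse, the free boundary problem given by Griffith's criterion has a unique global regular solution. The front straightens at the sharp rate $t^{-1/2}$, and we identify its asymptotic profile. Such behavior had been predicted by formal perturbation theory. A hodograph transform turns the problem into a single quasilinear wave equation on a cone over $SO(3)$, which is solved using weighted space-time energy estimates and one elliptic estimate at the vertex.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the long time behavior of a planar crack in three dimensions whose front moves by Griffith's criterion. In the scalar model of \cite{RBK}, the problem is
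\begin{equation}\label{main}
\begin{cases}
\partial_t^2u-\Delta u=\eps F, & y>0,\\
u=0, & y=0,\ x\ge f(t,z),\\
\partial_yu=0, & y=0,\ x<f(t,z),\\
f_t\ge0,\quad \mathcal G\le\Gamma(f,z),\quad f_t\,(\Gamma(f,z)-\mathcal G)=0,\\
(u,f)=(u_v,vt), & t\le0.
\end{cases}
\end{equation}
The unknowns are the displacement $u(t,x,y,z)$, which is extended oddly in $y$, and the front of the crack $\{y=0,\ x\le f(t,z)\}$. Let
\[U(x,y)=\operatorname{Im}\sqrt{x+iy},\qquad \nu=\sqrt{1+f_z^2-f_t^2}.\]
At the front the displacement has the singularity
\begin{equation}\label{tip}
u=k(t,z)\,U\Bigl(\frac{x-f}{\nu},y\Bigr)+o\bigl(|(x-f,y)|^{1/2}\bigr),
\end{equation}
and the energy release rate is $\mathcal G=\frac\pi4k^2$. This is the usual expression $K^2/(2\sqrt{1-V^2})$ in terms of the stress intensity factor $K$ and the normal speed $V$; see \cite{Freund}. For $0<v<1$, the function
\[u_v=U\Bigl(\frac{x-vt}{\alpha},y\Bigr),\qquad \alpha=\sqrt{1-v^2},\]
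describes a straight front running at speed $v$ through a material of toughness $\frac\pi4$. We perturb it by a body force and by a patch of variable toughness:
\begin{equation}\label{data}
F\in C_c^\infty(\{t>0,\ y>0\}),\qquad \Gamma(x,z)=\frac\pi4\bigl(1+\eps\gamma(x,z)\bigr),\quad \gamma\in C_c^\infty(\{x>0\}).
\end{equation}

When nothing depends on $z$, the classical solutions of \cite{Kostrov} and \cite{Eshelby} reduce the problem to an ordinary differential equation for the tip. Curved fronts were first analyzed in \cite{RBK}, to first order in the deviation from straightness. It was found there that a front which has crossed a heterogeneous region recovers its shape, but only slowly. For $F=0$, the first order theory of \cite{RBK}, \cite{PR} amounts to
\[f-vt\approx-\frac{\eps\alpha^2}{\pi}\iint_{|z-\zeta|<\alpha(t-s)}\frac{\gamma(vs,\zeta)\,ds\,d\zeta}{\sqrt{\alpha^2(t-s)^2-(z-\zeta)^2}}.\]
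The linear theory was rederived by matched asymptotics in \cite{NA}, and the expansion was carried to second order in \cite{KFA}, \cite{KA}, where nonlinear focusing of the front is discussed. These expansions are formal. Their higher order terms contain more derivatives of $f$, and the linear decay is not integrable in time.

On the rigorous side, wave equations on domains with prescribed growing cracks are solved in \cite{DL}. In two dimensions, the energy balance for a smoothly moving tip is characterized in \cite{CLT}, and evolutions satisfying a weak maximal dissipation condition within a constrained class are constructed in \cite{DLT}. We know of no earlier proof that the straight front is stable for the nonlinear problem \eqref{main}. Our main result provides one. The notion of a regular solution, which asks only for conormal regularity at the front and imposes nothing at infinity, is defined in Section \ref{sec_not}.

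\begin{theorem}\label{main_thm}
Let $0<v<1$ and $m\ge2$, and let $F,\gamma$ be as in \eqref{data}. If $\eps>0$ is sufficiently small, then \eqref{main} has a global solution $(u,f)$ that is regular of order $m$. Any solution on $\{t<T\}$ that is regular of order $2$ coincides with it. Moreover, $\|u(t)-u_v(t)\|_{L^\infty}\to0$ as $t\to\infty$, we have $f=vt$ for $|z|\ge\alpha t+C$, and
\begin{equation}\label{decay}
|\partial_{t,z}^{\le m+1}(f-vt)|\lesssim\eps\,\la t\ra^{-1/2}\la\alpha t-|z|\ra^{-1/2}.
\end{equation}
For $|z|\le\alpha t-1$,
\begin{equation}\label{profile}
f(t,z)-vt=\frac{c_\eps+O\bigl(\eps(\alpha t-|z|)^{-1/3}\bigr)}{\sqrt{\alpha^2t^2-z^2}},\qquad c_\eps=\frac{4\alpha^2}{\pi^2v}\,\eps\,\mathcal W+O(\eps^2),
\end{equation}
where $c_\eps$ is a constant and
\[\mathcal W=2\int_{y>0}F\,\partial_tu_v\,dt\,dx\,dy\,dz-\frac\pi4\int\gamma\,dx\,dz.\]
\end{theorem}

To leading order, $\eps\mathcal W$ is the work done by the force minus the excess fracture energy of the patch. If $\mathcal W\ne0$, then taking $\alpha t-|z|$ to be a large constant in \eqref{profile} gives $\sup_z|f-vt|\approx\eps t^{-1/2}$ for large $t$. So the rate in \eqref{decay} is sharp.

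The theorem is specific to the scalar model and to localized perturbations. For tensile cracks in vectorial elasticity, the linearized front carries waves that do not decay \cite{RF}. For random toughness, the linearized scalar front roughens logarithmically \cite{PR}. We treat neither situation, nor the $z$-periodic heterogeneities that also appear in \cite{RBK}.

Problem \eqref{main} is a hyperbolic counterpart of the thin one-phase problem, and we fix the front by means of the domain variation that was introduced for the elliptic problem in \cite{DSR}. The field and the front are then described by a single function $w$. It solves a variational quasilinear equation for which Griffith's criterion is the natural boundary condition. The equation carries the degenerate weight $U_x^2$, whose angular part is the density of Haar measure on $SO(3)$. After lifting to that group, every direction except the radial one is spanned by symmetries of the linear operator. Only one normal derivative then has to be recovered from the equation.

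For the global analysis we conjugate to hyperbolic coordinates inside a light cone, as in \cite{Tataru}. Our multiplier is a weighted scaling vector field. It combines a weight of $r^p$ type \cite{DR} with a ghost weight \cite{Alinhac}, a pairing that appears in \cite{MR}. Pointwise bounds come from space-time Sobolev inequalities in the spirit of \cite{MTT}, and as in \cite{AMW} the iteration is closed using space-time $L^2$ norms alone. The loss of derivatives caused by the nonlinear boundary condition is avoided by iterating on the differentiated equation, which is an elementary form of the paralinearization in \cite{Hormander}. The sharp decay is obtained afterwards from the fundamental solution of the two-dimensional wave equation.

\section{Notation}\label{sec_not}

We write $\la s\ra=1+|s|$, $\Box=\partial_t^2-\Delta$, and
\[Q(w,\varphi)=-w_t\varphi_t+w_x\varphi_x+w_y\varphi_y+w_z\varphi_z,\qquad Q(w)=Q(w,w).\]
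Indices are raised with this form. Implicit constants may depend on $v,m,F,\gamma$, but not on $\eps$.

Polar coordinates about the line $x=y=0$ and about the front are given by
\[x+iy=re^{i\theta},\qquad x-f(t,z)+iy=Re^{i\vartheta},\qquad 0\le\theta,\vartheta\le\pi.\]
A function $b(t,z,R,\vartheta)$ belongs to $\B^m$ if its derivatives of order at most $m$ with respect to $\partial_t,\partial_z,R\partial_R,\partial_\vartheta$ are continuous up to $R=0$. The same notation is used in the variables $(t,z,r,\theta)$. Any such derivative that contains a factor $R\partial_R$ vanishes at $R=0$, since otherwise a derivative of lower order would be unbounded. By the chain rule, $\B^m$ is preserved by composition with smooth functions. It is also preserved, in both directions, by changes of variables
\begin{equation}\label{bchange}
(t,z,\log R,\vartheta)\mapsto(t',z',\log R+b,\vartheta'),\qquad t',z',b,\vartheta'\in\B^m,
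\end{equation}
whose Jacobian is nonzero up to $R=0$. We call $(u,f)$ \emph{regular of order $m$} if
\[f\in C^{m+1},\qquad f_t^2<1+f_z^2,\qquad u=b\,U(x-f,y)\quad\text{with } b\in\B^m.\]

For a regular pair of order $2$ that solves the first three equations of \eqref{main}, the expansion \eqref{tip} is automatic. Indeed, as $\lambda\to0$, the function $\lambda^{-1/2}u(t,f+\lambda\xi,\lambda y,z)$ converges in $C^2$, locally away from $\xi=y=0$. The limit $u^0$ is homogeneous of degree $\frac12$ in $(\xi,y)$, satisfies the boundary conditions, and solves $\nu^2u^0_{\xi\xi}+u^0_{yy}=0$. Hence $u^0=kU(\xi/\nu,y)$.

Regularity and the value of $k$ are unchanged by Lorentz transformations of $(t,x,z)$, provided the crack is again of the form $\{x'\le f'(t',z')\}$. To see this, note that $x'-f'=c\,(x-f)$ with $0<c\in C^m$. The two systems of polar coordinates are thus related as in \eqref{bchange}, and $U(x'-f',y)/U(x-f,y)$ is a smooth positive function of $(c,\vartheta)$. The invariance of $k$ holds because $Q((x-f)/\nu)=1$ on the front.

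Let $G=SO(3)$ carry the bi-invariant metric for which the distance to the identity is the rotation angle $\theta\in[0,\pi]$. Let $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ be an orthonormal frame of left invariant vector fields. The Laplacian $\Omega\cdot\Omega$ commutes with each $\Omega_i$, and its eigenvalues are $-j(j+1)$, $j=0,1,2,\dots$. Functions of $\theta$ are identified with class functions on $G$. In particular, $\cos\theta=\frac12(\operatorname{tr}g-1)$ is smooth, and on class functions the normalized Haar measure is $dg=\frac2\pi\sin^2\frac\theta2\,d\theta$. We set
\[\M=\R^2_{t,z}\times[0,\infty)_r\times G,\qquad dV=dt\,dz\,dr\,dg,\qquad \partial w=(w_t,w_z,w_r,r^{-1}\Omega w).\]
Since $U_x=-\frac12r^{-1/2}\sin\frac\theta2$, on class functions we have
\begin{equation}\label{measure}
dV=\frac8\pi U_x^2\,dt\,dx\,dy\,dz.
\end{equation}
The expressions $Q(w)$ and $w_x$ extend to all functions on $\M$ by
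\[Q(w)=-w_t^2+w_z^2+w_r^2+r^{-2}|\Omega w|^2,\qquad w_x=Q(w,r\cos\theta).\]

In the cone $t>|(z,r)|$ we use the coordinates $X=(\sigma,\eta,\rho,g)$ defined by
\[t=\tau\cosh\eta,\qquad z=\tau\sinh\eta,\qquad \tau=e^\sigma\cosh\rho,\qquad r=e^\sigma\sinh\rho.\]
With $\nabla=(\sech\rho\,\partial_\eta,\ \partial_\rho,\ \csch\rho\,\Omega)$, we have
\begin{equation}\label{hyp}
Q(w)=e^{-2\sigma}(-w_\sigma^2+|\nabla w|^2),\qquad dV=\tau e^{2\sigma}\,dX,\qquad dX=d\sigma\,d\eta\,d\rho\,dg.
\end{equation}
The solution will be supported in $\K=\{t\ge3+|(z,r)|\}$. There $\tau\ge r+3$ and $e^{2\sigma}\ge3t$, so that
\begin{equation}\label{onK}
\sigma-\rho>1,\qquad |\eta|\le\sigma\qquad\text{on }\K.
\end{equation}

We write $D\psi=(\psi,\psi_\sigma,\nabla\psi)$ and $\V=\{\psi:D\psi\in L^2(dX)\}$, and $\la\cdot,\cdot\ra$ is the $L^2(dX)$ pairing. The admissible vector fields are
\[Z=(\partial_\sigma,\partial_\eta,\Omega),\]
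which generate scaling, the boost along the front, and translations of $G$. The operator $\Lambda=1-Z\cdot Z$ commutes with $D$. The spaces $H^s=\Lambda^{-s/2}L^2$ and $W^{2,\infty}$ always refer to the five-dimensional manifold $\R^2_{\sigma,\eta}\times G$. In mixed norms the outer norm is taken in $\rho\in(0,\infty)$. We set
\[\|P\|_{Y^i}^2=\|P\|_{L^2H^i}^2+\|\partial_\rho P\|_{L^2H^{i-1}}^2,\qquad \|a\|_\A=\|a\|_{L^\infty W^{2,\infty}}+\|\partial_\rho a\|_{(L^2+L^\infty)W^{2,\infty}}.\]
As $H^1(0,\infty)\subset L^2\cap L^\infty$, the space $\A$ is an algebra. Its elements are multipliers of $L^2H^s$ and $H^1H^s$ for $|s|\le2$, and so of $Y^i$ for $|i|\le1$.

\section{Reduction to a quasilinear wave equation}\label{sec_red}

In any Lorentz frame, and wherever Griffith's criterion holds with equality, a regular solution satisfies a problem of the form
\begin{equation}\label{frame}
\Box u=\eps F,\qquad u_y=0\ \text{ on the crack},\qquad k^2=1+\eps\gamma(t,f,z).
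\end{equation}
Here $F$ is supported in $y>0$, and $\gamma$ is now a smooth function of $(t,x,z)$. We seek the solution in the form
\begin{equation}\label{hodo}
u\circ\Phi=U,\qquad \Phi(t,x,y,z)=(t,x+w,y,z),\qquad f=w|_{r=0}.
\end{equation}
The first lemma translates regularity between $u$ and $w$.

\begin{lemma}\label{lem_hodo}
\textup{(a)} Suppose that $w,w_t,w_z,w_r,r^{-1}w_\theta\in\B^m$, and that $w_r$, $r^{-1}w_\theta$, and $w_t|_{r=0}$ are uniformly small. Then \eqref{hodo} defines a pair $(u,f)$ that is regular of order $m$.

\textup{(b)} Suppose that $(u,f)$ is regular of order $2$ and satisfies \eqref{tip}, and that $f_t=f_z=0$ and $k=1$ at $(t_*,z_*)$. Then near that point of the front, \eqref{hodo} holds with $w=f+rc$, $c\in\B^2$. Moreover, $\partial w\to0$ as $(t,z,r)\to(t_*,z_*,0)$.
\end{lemma}

\begin{proof}
In (a), $\Phi$ is a homeomorphism of $\{y\ge0\}$ because $w_x$ is small. The trace $f$ does not depend on $\theta$ and lies in $C^{m+1}$, and $w=f+rc$ with $c=\int_0^1w_r(t,z,sr,\theta)\,ds\in\B^m$. In polar coordinates $\Phi$ reads $Re^{i\vartheta}=r(e^{i\theta}+c)$. Since $c$, $rc_r$, and $c_\theta$ are small, this is of the type \eqref{bchange}. Finally,
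\begin{equation}\label{bc}
b^2=\frac{1-\cos\theta}{|e^{i\theta}+c|-\cos\theta-c}=\frac{|e^{i\theta}+c|+\cos\theta+c}{1+\cos\theta}
\end{equation}
shows that $b$ is a smooth function of $(c,\theta)$.

In (b), we have $b=1$ over $(t_*,z_*)$ when $R=0$. So $b-1$, $Rb_R$, and $b_\vartheta$ tend to zero there, and
\[\sqrt r\,e^{i\theta/2}=\sqrt R\Bigl(b^{-1}\cos\frac\vartheta2+ib\sin\frac\vartheta2\Bigr)\]
is locally a change of variables of the type \eqref{bchange}. It satisfies $r\sin\theta=y$ and $\sqrt r\sin\frac\theta2=u$. Thus \eqref{hodo} holds with $c=(R\cos\vartheta-r\cos\theta)/r$. This is a smooth function of $(b,\vartheta)$ that vanishes when $b=1$, which gives the remaining claims.
\end{proof}

Fix $\chi_0\in C_c^\infty([0,\infty))$ with $\chi_0(0)=1$, and define on $\M$ the Lagrangian $\mathscr L=L+\eps\mathscr S$, where
\begin{equation}\label{lagr}
L=\frac{Q(w)}{2(1+w_x)},\qquad \mathscr S=\frac1{U_x}\int_0^wF(t,x+s,y,z)\,ds-\partial_r\Bigl(\chi_0(r)\int_0^w\gamma(t,s,z)\,ds\Bigr).
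\end{equation}
Both terms are smooth functions of the point of $\M$ and of $(w,\partial w)$ when $w_x>-1$, and $\mathscr S$ is affine in $\partial w$. A \emph{critical point} of a Lagrangian is a function at which the first variation of the action vanishes for every $\varphi$ with compact support and with $\varphi,\partial\varphi$ bounded. The support may meet $r=0$, where such a $\varphi$ is independent of $g$. For $\mathscr L$ the condition is
\begin{equation}\label{weak}
\int L'(\partial w)\cdot\partial\varphi\,dV=-\eps\int\frac{F\circ\Phi}{U_x}\varphi\,dV-\eps\int_{r=0}\gamma(t,w,z)\varphi\,dt\,dz.
\end{equation}

\begin{proposition}\label{prop_equiv}
In either case of Lemma \ref{lem_hodo}, $(u,f)$ solves \eqref{frame} if and only if $w$ is a critical point of $\mathscr L$.
\end{proposition}

\begin{proof}
The momentum current $\T^\mu[u]=u_x\partial^\mu u-\frac12\delta^\mu_xQ(u)$ has divergence $-u_x\Box u$. Put $J=1+w_x$, so that $(\partial_\mu u)\circ\Phi=\partial_\mu U-J^{-1}U_x\partial_\mu w$. In Cartesian components, $L'$ is $L^\mu=J^{-1}\partial^\mu w-\frac12\delta^\mu_xJ^{-2}Q(w)$. We claim that
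\begin{equation}\label{piola}
J\,(d\Phi)^{-1}\,\T[u]\circ\Phi=\T[U]-U_x^2L'(\partial w).
\end{equation}
For $\mu\ne x$, both sides equal $U_x\partial^\mu U-J^{-1}U_x^2\partial^\mu w$. The $x$-component of the left side is $\T^x-\sum_{\mu\ne x}w_\mu\T^\mu$, and in this component both sides equal $\frac12J^{-2}U_x^2(1+Q(w)-w_x^2)-\frac12U_y^2$. The left side of \eqref{piola} is the Piola transform of $\T[u]$, which preserves fluxes through hypersurfaces. In particular,
\begin{equation}\label{interior}
\Div\bigl(U_x^2L'(\partial w)\bigr)=U_x\,(\Box u)\circ\Phi,\qquad r>0.
\end{equation}
On $\theta=\pi$ we have $U_y=0$, and hence $u_y\circ\Phi=-U_xL^y$. So the condition on the crack says that $L^y=0$ there.

Assume now that the first two equations of \eqref{frame} hold, so that \eqref{tip} is available. We show that the radial component of $L'$ satisfies
\begin{equation}\label{flux}
\lim_{r\to0}\int_GL^r(\partial w)\,dg=k^2-1.
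\end{equation}
At a given $(t,z)$, the limit depends only on $f_t$, $f_z$, and $c|_{r=0}$. By \eqref{bc}, we may therefore assume that $f$ is affine, that $k$ is constant, and that \eqref{tip} has no error term. The flux of $\T[u]$ per unit $dt\,dz$ through the image of $\{r=\text{const}\}$ is then the integral of
\[(\T^x-f_t\T^t-f_z\T^z)\,dy-\T^y\,dx=\tfrac12(\nu^2u_x^2-u_y^2)\,dy-u_xu_y\,dx=-\frac{k^2}8\,d\arg\Bigl(\frac{x-f}\nu+iy\Bigr)\]
along an arc from $\vartheta=0$ to $\vartheta=\pi$. It equals $-\frac\pi8k^2$. Similarly, the flux of $\T[U]$ is $-\frac\pi8$. Now \eqref{piola} and \eqref{measure} give \eqref{flux}.

By averaging over conjugations, it suffices to test \eqref{weak} with class functions. We integrate by parts in $\{r>\delta\}$, using \eqref{measure}, and let $\delta\to0$. There is no contribution from $\theta=0$, where $U_x=0$. By \eqref{interior} and \eqref{flux}, the conditions in the interior, on $\theta=\pi$, and on $r=0$ are, in turn, the three equations of \eqref{frame}.
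\end{proof}

\section{Energy and elliptic bounds}

We fix $\kappa=\frac18$ and conjugate the unknown and the test function by
\begin{equation}\label{conj}
w=\tau^{-1/2}e^{\kappa\sigma}\psi,\qquad \varphi=\tau^{-1/2}e^{-\kappa\sigma}\phi.
\end{equation}
The factor $\tau^{-1/2}$ replaces $\partial_\sigma$ by $\partial_\sigma-\frac12$ and $\partial_\rho$ by $\partial_\rho-\frac12\tanh\rho$. Integrating the cross terms by parts produces no boundary term, and leaves the potential $-\frac14+\frac12\sech^2\rho+\frac14\tanh^2\rho=\frac14\sech^2\rho$. So for $\phi$ of compact support, \eqref{hyp} gives $\int Q(w,\varphi)\,dV=B(\psi,\phi)$, where
\[B(\psi,\phi)=\int\Bigl(-(\psi_\sigma+\kappa\psi)(\phi_\sigma-\kappa\phi)+\nabla\psi\cdot\nabla\phi+\tfrac14\sech^2\rho\ \psi\phi\Bigr)\,dX.\]

In this section we study solutions $\psi\in\V$ of
\begin{equation}\label{linear}
B(\psi,\phi)+\la aD\psi,D\phi\ra=\la h,D\phi\ra\qquad\text{for all }\phi\in\V.
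\end{equation}
We always assume that $\|a\|_\A$ is sufficiently small, and that the matrix $a$ becomes symmetric when its first row and column are deleted. The basic energy estimate is the following.

\begin{lemma}\label{lem_energy}
If $h\in L^2H^1$, then \eqref{linear} has a unique solution $\psi\in\V$. For $i=0,-1$ and $h\in L^2H^{i+1}$, any solution $\psi\in\V$ satisfies
\begin{equation}\label{energy}
\|D\psi\|_{L^2H^i}\lesssim\|h\|_{L^2H^{i+1}}.
\end{equation}
\end{lemma}

\begin{proof}
Unmarked norms are in $L^2(dX)$. Let $\V_1=\{\phi\in\V:\phi_\sigma\in\V\}$. For $\phi\in\V_1$,
\begin{equation}\label{aerr}
|\la aD\phi,D\phi_\sigma\ra|+|\la aD\phi_\sigma,D\phi\ra|\lesssim\|a\|_\A\|D\phi\|^2.
\end{equation}
For the symmetric part of $a$ this follows by integrating by parts in $\sigma$. The antisymmetric part contributes only terms of the types $\phi_\sigma D\phi$ and $\phi\,D\phi_\sigma$, and the latter are also integrated by parts.

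Set $\dot\phi=\phi_\sigma+\kappa\phi$. Since $\|\phi_\sigma\pm\kappa\phi\|^2=\|\phi_\sigma\|^2+\kappa^2\|\phi\|^2$, we have
\[B(\phi,\dot\phi)=\kappa\Bigl(\|\dot\phi\|^2+\|\nabla\phi\|^2+\tfrac14\|\phi\sech\rho\|^2\Bigr)\ge\kappa^3\|D\phi\|^2.\]
By \eqref{aerr}, the form $E(\psi,\phi)=B(\psi,\dot\phi)+\la aD\psi,D\dot\phi\ra$ on $\V\times\V_1$ satisfies $E(\phi,\phi)\gtrsim\|D\phi\|^2$. It is continuous in $\psi$ for each $\phi$. Under these two conditions, Lions' lemma \cite[Chapter III]{Lions} states that any functional on $\V_1$ that is bounded in the norm of $\V$ equals $E(\psi,\cdot)$ for some $\psi\in\V$, with $\|D\psi\|$ controlled by the norm of the functional. We apply it to $\la h,D\dot\phi\ra=\la\kappa h-h_\sigma,D\phi\ra$. As $\phi\mapsto\dot\phi$ maps $\V_1$ onto $\V$, we obtain a solution that satisfies \eqref{energy} with $i=0$.

Next let $\psi\in\V$ be any solution, and let $\phi\in\V_1$ solve $\kappa\phi-\phi_\sigma=\psi$. Then
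\[B(\psi,\phi)=\kappa\Bigl(\|\psi\|^2+\|\nabla\phi\|^2+\tfrac14\|\phi\sech\rho\|^2\Bigr)\ge\kappa^3\|D\phi\|^2.\]
Thus \eqref{linear} and \eqref{aerr} give $\|D\psi\|_{L^2H^{-1}}\lesssim\|D\phi\|\lesssim\|h\|$. This is the case $i=-1$, and it implies uniqueness.
\end{proof}

We also need a bound on one normal derivative.

\begin{theorem}\label{thm_linear}
For $i=0,-1$ and $h\in Y^{i+1}$, any solution $\psi\in\V$ of \eqref{linear} satisfies
\begin{equation}\label{Ybound}
\|D\psi\|_{Y^i}\lesssim\|h\|_{Y^{i+1}}.
\end{equation}
\end{theorem}

The proof rests on an estimate of Kondrat'ev type \cite{Kondratiev} for the gradient $\tD=(\partial_\rho,\rho^{-1}\Omega)$ on the cone over $G$. Let $e$ run over a real orthonormal basis of eigenfunctions on $G$, with $\Omega\cdot\Omega e=-j(j+1)e$. Let $\mathcal E^s$ be the closed subspace of $L^2H^s$ that consists of the fields $\sum_e\tD(\psi_e(\sigma,\eta,\rho)\,e)$. A \emph{simple} function is a product $\phi_1(\sigma,\eta)\phi_2(\rho)e(g)$ with $\phi_1\in C_c^\infty(\R^2)$ and $\phi_2\in C_c^\infty([0,\infty))$, where $\phi_2$ vanishes near $0$ if $j\ge1$. Simple functions lie in $\V$.

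\begin{lemma}\label{lem_cone}
Let $q\in\mathcal E^s$, $h\in H^1H^s$, and $h_0\in L^2H^s$. If $\la q-h,\tD\phi\ra=\la h_0,\phi\ra$ for all simple $\phi$, then
\[\|\partial_\rho q\|_{L^2H^s}\lesssim\|\partial_\rho h\|_{L^2H^s}+\|h_0\|_{L^2H^s}.\]
\end{lemma}

\begin{proof}
Applying $\Lambda^{s/2}$, we may take $s=0$. We remove $h_0$ by subtracting $\int_0^\rho h_0$ from the radial component of $h$. After this we know only that $\partial_\rho h\in L^2$, so that $h=O(\la\rho\ra^{1/2})$.

Put $\mu=\sqrt{j(j+1)}$. The fields $\mu^{-1}\Omega e$ with $j\ge1$ are orthonormal, so it suffices to give a uniform bound for each $e$. Let $h_1$ be the coefficient of $e$ in the radial part of $h$, and let $h_2$ be the coefficient of $\mu^{-1}\Omega e$ in its angular part. The corresponding coefficients of $q$ are $\psi_e'$ and $\mu\psi_e/\rho$. All of these are functions of $\rho$ with values in $L^2(\R^2)$.

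If $j=0$, then $\phi_2'$ is an arbitrary element of $C_c^\infty([0,\infty))$, and so $\psi_e'=h_1$. If $j\ge1$, then
\[-\psi_e''+\mu^2\rho^{-2}\psi_e=-h_1'+\mu\rho^{-1}h_2.\]
Set $g_+=\mu h_2-jh_1$, $g_-=\mu h_2+(j+1)h_1$, and
\[I_+(\rho)=\int_1^\infty g_+(\rho\xi)\,\xi^{-j-1}\,d\xi,\qquad I_-(\rho)=\int_0^1g_-(\rho\xi)\,\xi^j\,d\xi.\]
These are $O(\la\rho\ra^{1/2})$, and they satisfy $\rho I_+'=jI_+-g_+$ and $\rho I_-'=g_--(j+1)I_-$. It follows that $\rho(I_++I_-)/(2j+1)$ solves the same equation as $\psi_e$. The difference of the two is $c_1\rho^{j+1}+c_2\rho^{-j}$, and $\psi_e/\rho\in L^2$ forces $c_1=c_2=0$. Hence
\[\frac{\mu\psi_e}\rho=\frac{\mu(I_++I_-)}{2j+1},\qquad \psi_e'=h_1+\frac{(j+1)I_+-jI_-}{2j+1}.\]
By Minkowski's inequality, $\|I_+'\|_{L^2}\le(j-\frac12)^{-1}\|g_+'\|_{L^2}$ and $\|I_-'\|_{L^2}\le(j+\frac32)^{-1}\|g_-'\|_{L^2}$. Both are $O(\|h_1'\|_{L^2}+\|h_2'\|_{L^2})$ uniformly in $j\ge1$.
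\end{proof}

Let $\Pi$ be the orthogonal projection onto $\mathcal E^0$. It commutes with $\Lambda$, so it also projects $L^2H^s$ onto $\mathcal E^s$. Lemma \ref{lem_cone}, with $q=\Pi h$ and $h_0=0$, shows that $\Pi$ is bounded on $H^1H^s$.

\begin{proof}[Proof of Theorem \ref{thm_linear}]
Let $A=\|D\psi\|_{L^2H^i}+\|h\|_{Y^i}$. By \eqref{energy}, it is enough to show that $\|D\psi\|_{H^1H^{i-1}}\lesssim A$. We split
\[D=(D',\Theta\tD),\qquad D'=(1,\partial_\sigma,\sech\rho\,\partial_\eta),\]
where $\Theta$ multiplies the angular components by $\rho\csch\rho$. Since $\partial_\rho$ is a component of $D$ and commutes with $Z$, and since $\rho^{-1}\lesssim1+\csch\rho$,
\begin{equation}\label{tang}
\|D'\psi\|_{H^1H^{i-1}}+\|\Omega\psi\|_{H^1H^{i-1}}+\|\tD\psi\|_{L^2H^{i-1}}\lesssim A.
\end{equation}
Write $h=(h_{(1)},h_{(2)})$ and $a=(a_{ll'})_{l,l'=1,2}$ for the corresponding blocks. In \eqref{linear}, the terms that are paired with $D'\phi$ can be moved to the right and written as $\la h_0,\phi\ra$, with $\|h_0\|_{L^2H^{i-1}}\lesssim A$. This leaves
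\[\la(I+\tilde a)\tD\psi-\tilde h,\tD\phi\ra=\la h_0,\phi\ra,\qquad \tilde a=\Theta a_{22}\Theta,\quad \tilde h=\Theta h_{(2)}-\Theta a_{21}D'\psi+(I-\Theta^2)\tD\psi.\]
The last term of $\tilde h$ is $(0,\rho^{-1}(1-\rho^2\csch^2\rho)\Omega\psi)$, and its coefficient is bounded and has a bounded derivative. So $\|\tilde h\|_{H^1H^{i-1}}\lesssim A$ by \eqref{tang}. Lemma \ref{lem_cone} applies to $q=(I+\Pi\tilde a)\tD\psi\in\mathcal E^{i-1}$ and gives $\|q\|_{H^1H^{i-1}}\lesssim A$.

The operator $\Pi\tilde a$ has small norm on both $L^2H^{i-1}$ and $H^1H^{i-1}$. The first bound shows that $\tD\psi=\sum_{l\ge0}(-\Pi\tilde a)^lq$. The second then gives $\|\tD\psi\|_{H^1H^{i-1}}\lesssim A$, which with \eqref{tang} finishes the proof.
\end{proof}

The last result of this section is a local energy argument. It will give both finite speed of propagation and uniqueness.

\begin{lemma}\label{lem_unique}
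Let $\mathcal P=\{(t_*,z_*,r_*)\}\times G\subset\M$, where $r_*\ge0$. Let $w,\tilde w$ be critical points, near $\mathcal P$, of a smooth Lagrangian whose Hessian with respect to $\partial w$ equals $Q$ when $\partial w=0$. Assume that $w,\tilde w,\partial w,\partial\tilde w$ and their $t$-derivatives are bounded, and that $\partial w,\partial\tilde w\to0$ at $\mathcal P$. Let $\ell$ vanish on $\mathcal P$, with $\partial\ell$ bounded, $\ell_t>0$, and $Q(\ell)\le-c<0$. If $w=\tilde w$ where $\ell<0$, then $w=\tilde w$ near $\mathcal P$.
\end{lemma}

\begin{proof}
Let $d=w-\tilde w$ and $\mathbf d=(d,\partial d)$. Then $\int H\mathbf d\cdot(\varphi,\partial\varphi)\,dV=0$, where $H$ is an average of Hessians of the Lagrangian. This matrix is symmetric, $H$ and $H_t$ are bounded, and the block that acts on derivatives tends to $Q$ at $\mathcal P$. Set
\[\ell'=\ell+|(t,z,r)-(t_*,z_*,r_*)|^2,\qquad \zeta=(\delta-\ell')_+,\qquad O=\{\ell'<\delta\}.\]
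The support of $\zeta d$ lies within $\sqrt\delta$ of $\mathcal P$. Taking $\varphi=\zeta d_t$ and integrating by parts in $t$ gives
\[\int_O\Bigl(\tfrac12\ell'_t\,H\mathbf d\cdot\mathbf d-d_t\,H\mathbf d\cdot(0,\partial\ell')\Bigr)\,dV=\frac12\int_O\zeta\,H_t\mathbf d\cdot\mathbf d\,dV.\]
Since $\frac12\ell'_tQ(d)-d_tQ(d,\ell')\gtrsim|\partial d|^2$ near $\mathcal P$, we get $\|\partial d\|_{L^2(O)}\lesssim\|d\|_{L^2(O)}$ uniformly for small $\delta$. On the other hand, $\int_O\ell'_td^2\,dV=2\int_O\zeta dd_t\,dV$ shows that $\|d\|_{L^2(O)}\lesssim\delta\|d_t\|_{L^2(O)}$. So $d=0$ in $O$ when $\delta$ is small.
\end{proof}

\section{Decay estimates}

The Sobolev embeddings $H^3(\R^2\times G)\subset L^\infty$ and $H^1(0,\infty)\subset L^\infty$ give the space-time bounds
\begin{equation}\label{sobolev}
\|Z^{\le i-4}P\|_{L^\infty}+\|\partial_\rho Z^{\le i-4}P\|_{L^2L^\infty}\lesssim\|P\|_{Y^i},\qquad \|P\|_\A\lesssim\|P\|_{Y^6}.
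\end{equation}
They also show that $Z^{\le i-4}P$ is continuous up to $\rho=0$. Through \eqref{conj}, a bound on $D\psi$ becomes a decay estimate for $w$. For the two quantities that make up $L$, it takes the following form.

\begin{lemma}\label{lem_null}
Let $w$ and $\psi$ be related by \eqref{conj}, and set $\omega=e^{(\kappa-3/2)\sigma}\cosh^{1/2}\rho$. Then
\[Q(w)\,dV=e^{2\kappa\sigma}\,\mathsf q(D\psi)\,dX,\qquad w_x=\omega\,\mathsf e(D\psi),\qquad |w_r|+r^{-1}|\Omega w|\lesssim\omega|D\psi|.\]
Here $\mathsf q$ is a quadratic form and $\mathsf e$ is a linear form, and their coefficients are bounded together with all derivatives in $Z$ and $\partial_\rho$. Where $\sigma\ge\rho$, we have $\omega\le e^{(\kappa-1)\sigma}\le1$.
\end{lemma}

\begin{proof}
By \eqref{conj}, $(w_\sigma,\nabla w)$ is $\tau^{-1/2}e^{\kappa\sigma}$ times a linear function of $D\psi$ with such coefficients. The first identity then follows from \eqref{hyp}. For $x=e^\sigma\sinh\rho\cos\theta$ we have
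\[(x_\sigma,\nabla x)=\tau\,(\tanh\rho\cos\theta,\ 0,\ \cos\theta,\ \sech\rho\ \Omega\cos\theta).\]
Since $w_x=Q(w,x)$ and $\tau^{1/2}e^{(\kappa-2)\sigma}=\omega$, the second identity follows as well. The same argument applies to $w_r=Q(w,r)$, and $r^{-1}\Omega w=e^{-\sigma}\csch\rho\,\Omega w$.
\end{proof}

These bounds will close the iteration, but they do not give the sharp rate for the front. For that we use an estimate for the two-dimensional wave equation with a source that is supported where $\rho$ is bounded.

\begin{lemma}\label{lem_decay}
Let $\hat w(t,z,r)$ be locally Lipschitz on $\{r\ge0\}$ and supported in $\K$. Suppose that
\[\int Q(\hat w,\varphi)\,dt\,dz\,dr=\int\varphi\,d\m\quad\text{for }\varphi\in C_c^\infty(\R^2\times[0,\infty)),\qquad d\m=M(\sigma,\eta,\rho)\,d\sigma\,d\eta\,d\lambda(\rho),\]
where $\lambda$ is Lebesgue measure on a fixed interval $[0,\rho_0]$ plus the Dirac mass at $0$. Assume that $M$ is supported in $\K$, and that
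\[|\partial_{\sigma,\eta}^{\le j}M|\le e^{-3\sigma/4}M_*(\rho),\qquad \int M_*\,d\lambda\le A.\]
Then on $\K\cap\{r=0\}$,
\begin{equation}\label{edge}
|\partial_{t,z}^{\le j}\hat w|\lesssim A\tau^{-1},\qquad \Bigl|\tau\hat w-\frac1\pi\int d\m\Bigr|\lesssim A(t-|z|)^{-1/3}.
\end{equation}
\end{lemma}

\begin{proof}
The even extension of $\hat w$ in $r$ solves the wave equation on $\R^{1+2}$, and its source is the sum of $\m$ and the reflection of $\m$. It is therefore the convolution of this source with the forward fundamental solution $\frac1{2\pi}(t^2-z^2-r^2)_+^{-1/2}$. The latter is continuous in $r$ with values in $L^1_{\rm loc}(\R^2)$, so we may restrict to $r=0$. The squared proper time from $(\sigma,\eta,\rho)$ to $(\sigma_0,\eta_0,0)$ is
\[(e^{\sigma_0}-e^{\sigma+d})(e^{\sigma_0}-e^{\sigma-d}),\qquad \cosh d=\cosh\rho\,\cosh(\eta-\eta_0).\]
Hence, with $s=\sigma_0-\sigma$,
\begin{equation}\label{conv}
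(\tau\hat w)(\sigma_0,\eta_0,0)=\frac1\pi\int E\,d\m,\qquad E=\frac{\mathbf 1_{s>d}}{\sqrt{(1-e^{d-s})(1-e^{-d-s})}}.
\end{equation}

Note that $|\eta-\eta_0|\le d\le|\eta-\eta_0|+\rho$. The integral of $E$ over a unit interval in $\sigma$ is $O(1+\log^+(1/d))$, and so it is $O(1+\log^+(1/|\eta-\eta_0|))$. Since $|\eta|\le\sigma$ on $\K$, it follows that
\begin{equation}\label{shell}
\int_{l\le\sigma\le l+1}(1+E)\,|d\m|\lesssim A(1+l)e^{-3l/4},\qquad l\ge0.
\end{equation}
Summing gives $|\tau\hat w|\lesssim A$. As \eqref{conv} is a convolution in $(\sigma,\eta)$, the same bound holds for $\partial_{\sigma,\eta}^{\le j}(\tau\hat w)$. On $r=0$ we have $\partial_t\pm\partial_z=(t\pm z)^{-1}(\partial_\sigma\pm\partial_\eta)$, and $t\pm z\ge3$ on $\K$. This proves the first estimate.

For the second, let $S=\sigma_0-|\eta_0|$, which is $\log(t-|z|)$ at the point under consideration. On the support of $\m$ we have $d-s\le2\sigma-S+\rho_0$. So $|E-1|\lesssim e^{2\sigma-S}$ where $2\sigma\le S-\rho_0-1$. Using \eqref{shell} elsewhere, we find
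\[\int|E-1|\,|d\m|\lesssim A\sum_{l\ge0}(1+l)e^{-3l/4}\min(1,e^{2l-S})\lesssim A(1+S)e^{-3S/8}\lesssim Ae^{-S/3}.\qedhere\]
\end{proof}

\section{Proof of Theorem \ref{main_thm}}

We pass to the rest frame of the unperturbed front,
\begin{equation}\label{boost}
t'=t_0+\frac{t-vx}\alpha,\qquad x'=\frac{x-vt}\alpha,
\end{equation}
in which $u_v$ becomes $U$. The primes are dropped until Section \ref{sec_end}, and we solve \eqref{frame}. Because $v>0$, the transformed function $\gamma(t,x,z)$ has compact support in $\{|x|\le1\}$. So there is a compact set $\K_0$ of points $(t,z,r)$ outside of which $F$ vanishes, and $\mathscr S$ vanishes for all $|w|\le1$. We fix $t_0\ge3$ so large that $\K_0\subset\K$.

Let $\beta=\beta(\sigma-\rho)$ be smooth, with $\beta=0$ for $\sigma-\rho\le0$ and $\beta=1$ for $\sigma-\rho\ge1$. Extended by zero, it is smooth on $\M$, and it equals $1$ near $\K$ by \eqref{onK}. We first construct a critical point of
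\[\mathscr L_\beta=\frac{Q(w)}{2(1+\beta w_x)}+\eps\beta\mathscr S.\]
By Lemma \ref{lem_null}, $(\mathscr L_\beta-\frac12Q(w))\,dV=e^{2\kappa\sigma}\mathscr N(X,D\psi)\,dX$, where
\[\mathscr N(X,p)=-\frac{\beta\omega\,\mathsf e(p)\,\mathsf q(p)}{2(1+\beta\omega\,\mathsf e(p))}+\eps\mathscr N_1(X,p).\]
We restrict to $|p|\le\delta_0$ for a small constant $\delta_0$. On the support of $\beta$ we have $|w|\le|\psi|$, so $\mathscr N_1$ is smooth and supported in $\K_0$.

The variation $\varphi$ in \eqref{conj} changes $\psi$ by $e^{-2\kappa\sigma}\phi$. The equation to be solved is therefore
\begin{equation}\label{nonlinear}
B(\psi,\phi)+\la N(X,D\psi),D\phi\ra=0\qquad\text{for all }\phi\in\V,
\end{equation}
where $N$ is obtained from $\partial_p\mathscr N$ by subtracting $2\kappa$ times the second component from the first. In particular, $\partial_pN$ has the symmetry required in \eqref{linear}. Call $H(X,p)$ a \emph{symbol} if all of its derivatives in $Z,\partial_\rho,\partial_p$ are bounded for $|p|\le\delta_0$. Then $\beta\omega$ is a symbol, and
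\begin{equation}\label{Nform}
N=N_0+\eps N_1,\qquad N_0=\beta\omega\,H(X,p)[p,p],
\end{equation}
where $H$ and $N_1$ are symbols and $N_1$ is supported in $\K_0$.

Let $n=m+6$. For a vector valued function $P$, set
\[a(P)=\partial_pN(X,P),\qquad \Rem(P)=\Lambda^n\bigl[N(X,P)\bigr]-a(P)\Lambda^nP.\]
We iterate on the equation for $\Lambda^n\psi$. Let $\psi_0=\Psi_0=0$. Given $\psi_j$, put $P_j=D\psi_j$, let $\Psi_{j+1}\in\V$ solve
\begin{equation}\label{iteration}
B(\Psi_{j+1},\phi)+\la a(P_j)D\Psi_{j+1},D\phi\ra=-\la\Rem(P_j),D\phi\ra\qquad\text{for all }\phi\in\V,
\end{equation}
and define $\psi_{j+1}=\Lambda^{-n}\Psi_{j+1}$.

\subsection{Multilinear estimates}
The remainder $\Rem(P)$ is one derivative smoother than $\Lambda^nP$, which compensates for the loss in \eqref{Ybound}. Precisely, if $\|P\|_{Y^{2n}},\|\tilde P\|_{Y^{2n}}\le\delta$ with $\delta$ small, then
\begin{align}
\|a(P)\|_\A&\lesssim\eps+\delta, & \|a(P)-a(\tilde P)\|_\A&\lesssim\|P-\tilde P\|_{Y^{2n-1}},\label{aest}\\
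\|\Rem(P)\|_{Y^1}&\lesssim\eps+\delta^2, & \|\Rem(P)-\Rem(\tilde P)\|_{Y^0}&\lesssim(\eps+\delta)\|P-\tilde P\|_{Y^{2n-1}}.\label{Rest}
\end{align}

For any symbol $H$, the chain rule and \eqref{sobolev} give
\[\|H(X,P)\|_\A\lesssim1,\qquad \|H(X,P)-H(X,\tilde P)\|_\A\lesssim\|P-\tilde P\|_\A.\]
Together with \eqref{Nform}, this proves \eqref{aest}.

Next we expand $\Lambda^n[N(X,P)]$ by the chain rule. The terms with $2n$ derivatives on a single factor $P$ cancel in $\Rem(P)$. By \eqref{Nform} and Taylor's formula in $p$, what remains is $\eps\Lambda^n[N_1(X,0)]$ plus a finite sum of terms
\[H(X,P)[Z^{I_1}P,\dots,Z^{I_l}P],\qquad |I_1|\le2n-1,\quad |I_2|,\dots,|I_l|\le n.\]
Here $H$ is a symbol, and either $l\ge2$, or $l=1$ and the term carries a factor $\eps$. For the first bound in \eqref{Rest}, we place $Z^{I_1}P$ in $Y^1$ and every other factor in $\A$. For the second, we take differences one factor at a time, placing the factor with $Z^{I_1}$ in $Y^0$ and the others in $\A$. Both steps are allowed because $Z^{\le n}$ maps $Y^{2n-1}$ into $Y^{n-1}\subset\A$.

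\subsection{Boundedness}
We claim that there is a constant $C_0$ such that, for $\eps$ small,
\begin{equation}\label{bounded}
\|P_j\|_{Y^{2n}}\le2C_0\eps\qquad\text{for all }j.
\end{equation}
Suppose that this holds for $j$. By \eqref{aest} and \eqref{Rest}, Lemma \ref{lem_energy} provides a unique solution of \eqref{iteration}. By \eqref{Ybound} with $i=0$,
\[\|P_{j+1}\|_{Y^{2n}}=\|D\Psi_{j+1}\|_{Y^0}\le C_0\bigl(\eps+(2C_0\eps)^2\bigr),\]
where $C_0$ is determined by the constants in \eqref{Ybound} and \eqref{Rest}. This closes the induction when $4C_0^2\eps\le1$. The construction commutes with conjugation in $G$, so each $\psi_j$ is a class function.

\subsection{Convergence}
The difference $\Psi_{j+1}-\Psi_j$ solves \eqref{linear} with $a=a(P_j)$ and
\[h=-\bigl(a(P_j)-a(P_{j-1})\bigr)D\Psi_j-\Rem(P_j)+\Rem(P_{j-1}).\]
By \eqref{Ybound} with $i=-1$ and \eqref{aest}--\eqref{bounded},
\[\|P_{j+1}-P_j\|_{Y^{2n-1}}\lesssim\|h\|_{Y^0}\lesssim\eps\|P_j-P_{j-1}\|_{Y^{2n-1}}.\]
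Thus $P_j$ converges to some $P=D\psi$, strongly in $Y^{2n-1}$ and weakly in $Y^{2n}$. The limit $\psi$ is a class function, and
\begin{equation}\label{final}
\|P\|_{Y^{2n}}\lesssim\eps.
\end{equation}
Using \eqref{aest} and \eqref{Rest} to pass to the limit in \eqref{iteration}, we get $B(\Lambda^n\psi,\phi)+\la\Lambda^n[N(X,P)],D\phi\ra=0$. Replacing $\phi$ by $\Lambda^{-n}\phi$ gives \eqref{nonlinear}.

\subsection{Regularity and support}
For every component of $P$ other than $\psi_\rho$, the derivative $\rho\partial_\rho$ is a linear function of $(P,ZP)$ with smooth coefficients. For instance,
\[\rho\partial_\rho(\csch\rho\,\Omega\psi)=\rho\csch\rho\ \Omega\psi_\rho-\rho\coth\rho\,(\csch\rho\,\Omega\psi).\]
Let $N^\rho$ be the component of $N$ that is paired with $\phi_\rho$. In $\rho>0$, equation \eqref{nonlinear} expresses $\rho\partial_\rho(\psi_\rho+N^\rho(X,P))$ as a function of $(X,P,ZP)$ that is smooth up to $\rho=0$. Since $\partial_pN$ is small, we can solve for $\rho\psi_{\rho\rho}$. This gives
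\[\rho\partial_\rho P=\mathcal F(X,P,ZP).\]
For $\rho$ in a bounded set, the derivatives of $\mathcal F$ are bounded, and those of $\mathcal F(X,0,0)$ are $O(\eps)$. By induction on $l$, using \eqref{sobolev} and \eqref{final}, the following functions are continuous up to $\rho=0$ and satisfy
\begin{equation}\label{conormal}
|(\rho\partial_\rho)^lZ^IP|\le C_{\rho_0}\,\eps\qquad\text{for }\rho\le\rho_0,\quad l+|I|\le2n-4.
\end{equation}

We next show that $\psi=0$ for $\sigma<\rho$. Let $\zeta=\zeta(\sigma-\rho)$ be smooth, nonincreasing, constant near $-\infty$, positive on $(-\infty,0)$, and zero on $[0,\infty)$. Take $\phi=\zeta\dot\psi$ in \eqref{nonlinear}, where $\dot\psi=\psi_\sigma+\kappa\psi$. As $N=0$ for $\sigma\le\rho$,
\[0=B(\psi,\zeta\dot\psi)=\int\Bigl(\bigl(\kappa\zeta-\tfrac12\zeta'\bigr)\bigl(\dot\psi^2+|\nabla\psi|^2+\tfrac14\psi^2\sech^2\rho\bigr)-\zeta'\dot\psi\psi_\rho\Bigr)\,dX.\]
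The terms that contain $\zeta'$ have a nonnegative sum, which proves the claim.

Define $w$ by \eqref{conj}, and extend it by zero outside the cone. It is supported in $\{\tau-r\ge1\}$, so it is a critical point of $\mathscr L_\beta$ on all of $\M$. The components of $\partial w$ are smooth linear combinations of those of $P$, and $\partial_t,\partial_z,r\partial_r$ are smooth linear combinations of $\partial_\sigma,\partial_\eta,\rho\partial_\rho$. Also, $\partial_\theta=\Omega_3$ along the subgroup generated by $\Omega_3$. Hence \eqref{conormal} gives the regularity that is required in Lemmas \ref{lem_hodo}(a) and \ref{lem_unique}.

Suppose that $\supp w$ contains a point with coordinates $(t_1,z_1,r_1)\notin\K$. Set
\[\ell=t+\sqrt{\mu^2+(z-z_1)^2+(r-r_1)^2}.\]
For small $\mu>0$, the set $\{\ell\le t_1+\mu\}$ is disjoint from $\K$, and it meets $\supp w$ in a nonempty compact set. Let $\mathcal P$ be the fiber through a point at which $\ell$ attains its minimum over that set. By continuity $\partial w=0$ on $\mathcal P$, and the zero function is a critical point near $\mathcal P$. Lemma \ref{lem_unique} gives $w=0$ near $\mathcal P$, a contradiction. Therefore $\supp w\subset\K$. Since $\beta=1$ near $\K$, it follows that $w$ is a critical point of $\mathscr L$.

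By Lemma \ref{lem_null}, $w_r$ and $r^{-1}w_\theta$ are $O(\eps)$. So is $w_t|_{r=0}$, because there $\partial_t\pm\partial_z=(t\pm z)^{-1}(\partial_\sigma\pm\partial_\eta)$ and $t\pm z\ge3$ on $\K$. Lemma \ref{lem_hodo}(a) and Proposition \ref{prop_equiv} now give a global solution $(u,f)$ of \eqref{frame} that is regular of order $m$, with $u=U$ outside $\K$. On $\K$,
\begin{equation}\label{field}
|(u-U)\circ\Phi|\lesssim|w|^{1/2},\qquad |w|\lesssim\eps\tau^{-3/8}\lesssim\eps t^{-3/16}.
\end{equation}

\subsection{Asymptotics of the front}
Away from the front, the nonlinearity comes only from the change of variables, and we remove it by returning to $u$. Fix $\rho_1\ge2$ with $\K_0\subset\{\rho<\rho_1\}$. Let $\chi(\rho)$ be smooth, with $\chi=1$ for $\rho\le\rho_1$ and $\chi=0$ for $\rho\ge\rho_1+1$. Define
\[\bar w=\int_Gw\,dg,\qquad w^\sharp=\frac4\pi\sqrt r\int_0^\pi(u-U)\sin\frac\theta2\,d\theta,\qquad \hat w=\chi\bar w+(1-\chi)w^\sharp.\]
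Then $\hat w$ is supported in $\K$, and $\hat w|_{r=0}=f$. On $\K\cap\{\rho\ge1\}$ we have $r>1>|f|$. So in $\{\rho\ge1\}$ the function $u-U$ satisfies the Dirichlet condition at $\theta=0$ and the Neumann condition at $\theta=\pi$. Integrating by parts in $\theta$ shows that $\Box_2w^\sharp=0$ for $\rho\ge\rho_1$, where $\Box_2=\partial_t^2-\partial_z^2-\partial_r^2$. Consequently, for $\varphi=\varphi(t,z,r)$,
\begin{multline}\label{source}
\int Q(\hat w,\varphi)\,dt\,dz\,dr=-\eps\int\frac{F\circ\Phi}{U_x}\varphi\,dV-\eps\int_{r=0}\gamma(t,f,z)\varphi\,dt\,dz\\
-\bigl\la N_0(X,P),D(\tau^{1/2}e^{\kappa\sigma}\chi\varphi)\bigr\ra+\int\varphi\,[\Box_2,\chi](\bar w-w^\sharp)\,dt\,dz\,dr.
\end{multline}
The first three terms on the right make up $\int Q(w,\chi\varphi)\,dV$, by \eqref{weak}. We check that each of the four terms is a measure of the kind allowed in Lemma \ref{lem_decay}, with $j=m+1$.

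The first two are supported in $\K_0$, and they satisfy the hypothesis with $A\lesssim\eps$.

In the third term we integrate by parts in $\sigma,\eta,\rho$. This produces a density on $\{\rho\le\rho_1+1\}$ and a density on $\{\rho=0\}$. For bounded $\rho$ we have $\tau^{1/2}e^{\kappa\sigma}\omega\approx e^{(2\kappa-1)\sigma}=e^{-3\sigma/4}$. By \eqref{Nform}, \eqref{sobolev}, and \eqref{final}, we may take
\[M_*(0)=C\eps^2,\qquad M_*(\rho)=C\eps\bigl(\eps+\|\partial_\rho P(\rho)\|_{H^{2n-1}}\bigr)\quad\text{for }\rho>0.\]
Thus $A\lesssim\eps^2$ for this term.

For the fourth term, fix $(\sigma_0,\eta_0)$. Apply the boost in $(t,z)$ that sends $\eta_0$ to $0$, and replace $w$ and $u$ by $e^{-\sigma_0}w(e^{\sigma_0}\cdot)$ and $e^{-\sigma_0/2}u(e^{\sigma_0}\cdot)$. This preserves \eqref{hodo}. On the fixed compact set $\{|\sigma|,|\eta|\le1,\ 1\le\rho\le\rho_1+2\}$, the new $w$ has $C^{m+3}$ norm $O(\eps e^{(\kappa-3/2)\sigma_0})$ by \eqref{conormal}. Taylor's formula for $u=U\circ\Phi^{-1}$ gives, on compact subsets of its interior,
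\[\|u-U+U_xw\|_{C^{m+2}}\lesssim\eps^2e^{(2\kappa-3)\sigma_0}.\]
Moreover,
\[\bar w-w^\sharp=-\frac4\pi\sqrt r\int_0^\pi(u-U+U_xw)\sin\frac\theta2\,d\theta.\]
Undoing the scaling, we see that $\bar w-w^\sharp$ and its derivatives in $(\sigma,\eta,\rho)$ up to order $m+2$ are $O(\eps^2e^{(2\kappa-2)\sigma})$ on the support of $\chi'$. Since
\[[\Box_2,\chi]=-e^{-2\sigma}(2\chi'\partial_\rho+\chi''+\chi'\tanh\rho),\qquad dt\,dz\,dr=e^{3\sigma}\cosh\rho\,d\sigma\,d\eta\,d\rho,\]
the fourth term also satisfies the hypothesis with $A\lesssim\eps^2$.

We conclude that $f$ satisfies \eqref{edge} with $j=m+1$ and $A\lesssim\eps$. By \eqref{source} and \eqref{measure}, the total mass of the source is
\begin{equation}\label{mass}
\int d\m=-\frac{8\eps}\pi\int_{y>0}FU_x\,dt\,dx\,dy\,dz-\eps\int\gamma(t,0,z)\,dt\,dz+O(\eps^2).
\end{equation}

\subsection{Uniqueness and conclusion}\label{sec_end}
We restore the primes, and write $f'$ for the front in the rest frame. By \eqref{boost} and the implicit function theorem, the front in the original frame is
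\begin{equation}\label{lab}
f(t,z)=vt+\alpha f'(t',z),\qquad t'=t_0+\alpha t-vf'(t',z).
\end{equation}
In particular $f_t=v+O(\eps)>0$. The pair $(u,f)$ is regular of order $m$ and satisfies the first four lines of \eqref{main}. On $\K$ we have $-t_0\le\alpha t\le2t'$. So the solution is the steady one for $t<-t_0/\alpha$, and \eqref{field} shows that $\|u(t)-u_v(t)\|_{L^\infty}\to0$.

Since $f'$ is supported in $\{t'-|z|\ge3\}$ and $t'=\alpha t+O(1)$, the support property, \eqref{decay}, and \eqref{profile} follow from \eqref{edge} and \eqref{lab}, with $c_\eps=\frac\alpha\pi\int d\m$. We have $U_{x'}=-\frac\alpha v\partial_tu_v$, and $dt'=\frac\alpha v\,dx$ on $\{x'=0\}$. Hence \eqref{mass} equals $\frac{4\alpha}{\pi v}\eps\mathcal W+O(\eps^2)$, which gives the stated value of $c_\eps$.

It remains to prove the following claim. Let $(\tilde u,\tilde f)$ be regular of order $2$ and satisfy the first four lines of \eqref{main} for $t<T$. If it agrees with $(u,f)$ for all sufficiently negative $t$, then the two agree for $t<T$. Applied to $(u_v,vt)$ with $T=0$, the claim shows that $(u,f)$ satisfies the last line of \eqref{main}. It also gives the uniqueness in Theorem \ref{main_thm}.

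Let $S$ be the closure in $\{t<T\}$ of the union of $\{u\ne\tilde u\}$ and the symmetric difference of the two cracks. Suppose that $S$ contains a point $(t_1,x_1,y_1,z_1)$. As $t$ is bounded below on $S$, the function
\[\ell=t+\sqrt{1+|(x,y,z)-(x_1,y_1,z_1)|^2}\]
attains its minimum over $S$ at some point $p_*$. We subtract a constant so that $\ell(p_*)=0$.

Suppose first that $p_*$ lies on neither front. Then the two cracks agree near $p_*$, since otherwise $S$ would contain points at which $\ell<0$. So near $p_*$ the difference $u-\tilde u$ is a $C^2$ solution of the homogeneous wave equation. If $p_*\in\{y=0\}$, it also satisfies a homogeneous Dirichlet or Neumann condition. The computation in the proof of Lemma \ref{lem_unique}, with Lebesgue measure and the form $Q$, gives $u=\tilde u$ near $p_*$. This contradicts $p_*\in S$.

Suppose next that $p_*$ lies on one of the fronts. That front is a timelike surface, so it contains points arbitrarily close to $p_*$ at which $\ell<0$. Near such points the two solutions agree. By continuity, $p_*$ lies on both fronts, and $f_t$, $f_z$, and $k$ have the same values there for both solutions. In particular $\tilde f_t>0$, so both satisfy $\mathcal G=\Gamma$ near $p_*$.

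After a Lorentz transformation of $(t,x,z)$ and division by the common value of $k$, we may assume that $f_t=f_z=0$ and $k=1$ at $p_*$. Both pairs then solve the same problem of the form \eqref{frame} near $p_*$. Lemma \ref{lem_hodo}(b) and Proposition \ref{prop_equiv} produce critical points $w,\tilde w$ of the same Lagrangian. For $y>0$, the function $U$ is strictly monotone in $x$, so the value of $u$ at a point determines the value of $\Phi^{-1}$ there. Hence $w=\tilde w$ where $\ell\circ\Phi<0$. Since $\partial w\to0$ at the fiber over $p_*$, the function $\ell\circ\Phi$ satisfies the hypotheses of Lemma \ref{lem_unique}. That lemma gives $w=\tilde w$ near the fiber, which again contradicts $p_*\in S$. So $S$ is empty, and Theorem \ref{main_thm} is proved. \qed

\begin{thebibliography}{99}

\bibitem{AMW} E. Adamson, J. Metcalfe, and C. Wang, \emph{The Strauss conjecture for the wave equation with scattering damping}, arXiv preprint, 2026.

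\bibitem{Alinhac} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001), 597--618.

\bibitem{CLT} M. Caponi, I. Lucardesi, and E. Tasso, \emph{Energy-dissipation balance of a smooth moving crack}, arXiv:1905.02498.

\bibitem{DR} M. Dafermos and I. Rodnianski, \emph{A new physical-space approach to decay for the wave equation with applications to black hole spacetimes}, XVIth International Congress on Mathematical Physics, World Scientific, 2010, 421--432.

\bibitem{DL} G. Dal Maso and C. J. Larsen, \emph{Existence for wave equations on domains with arbitrary growing cracks}, Rend. Lincei Mat. Appl. 22 (2011), 387--408.

\bibitem{DLT} G. Dal Maso, C. J. Larsen, and R. Toader, \emph{Existence for constrained dynamic Griffith fracture with a weak maximal dissipation condition}, J. Mech. Phys. Solids 95 (2016), 697--707.

\bibitem{DSR} D. De Silva and J.-M. Roquejoffre, \emph{Regularity in a one-phase free boundary problem for the fractional Laplacian}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 29 (2012), 335--367.

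\bibitem{Eshelby} J. D. Eshelby, \emph{The elastic field of a crack extending non-uniformly under general anti-plane loading}, J. Mech. Phys. Solids 17 (1969), 177--199.

\bibitem{Freund} L. B. Freund, \emph{Dynamic Fracture Mechanics}, Cambridge University Press, 1990.

\bibitem{Hormander} L. H\"ormander, \emph{The Nash--Moser theorem and paradifferential operators}, Analysis, et cetera, Academic Press, 1990, 429--449.

\bibitem{KA} I. Kolvin and M. Adda-Bedia, \emph{A comprehensive study of nonlinear perturbations in the dynamics of planar crack fronts}, arXiv:2404.18633.

\bibitem{KFA} I. Kolvin, J. Fineberg, and M. Adda-Bedia, \emph{Nonlinear focusing in dynamic crack fronts and the microbranching transition}, Phys. Rev. Lett. 119 (2017), 215505.

\bibitem{Kondratiev} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967), 209--292.

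\bibitem{Kostrov} B. V. Kostrov, \emph{Unsteady propagation of longitudinal shear cracks}, J. Appl. Math. Mech. 30 (1966), 1241--1248.

\bibitem{Lions} J.-L. Lions, \emph{\'Equations diff\'erentielles op\'erationnelles et probl\`emes aux limites}, Springer, 1961.

\bibitem{MR} J. Metcalfe and T. Rhoads, \emph{Long-time existence for systems of quasilinear wave equations}, La Matematica 2 (2023), 37--84.

\bibitem{MTT} J. Metcalfe, D. Tataru, and M. Tohaneanu, \emph{Price's law on nonstationary space-times}, Adv. Math. 230 (2012), 995--1028.

\bibitem{NA} A. N. Norris and I. D. Abrahams, \emph{A multiple scales approach to crack front waves}, arXiv:cond-mat/0610785.

\bibitem{PR} G. Perrin and J. R. Rice, \emph{Disordering of a dynamic planar crack front in a model elastic medium of randomly variable toughness}, J. Mech. Phys. Solids 42 (1994), 1047--1064.

\bibitem{RF} S. Ramanathan and D. S. Fisher, \emph{Dynamics and instabilities of planar tensile cracks in heterogeneous media}, Phys. Rev. Lett. 79 (1997), 877--880.

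\bibitem{RBK} J. R. Rice, Y. Ben-Zion, and K.-S. Kim, \emph{Three-dimensional perturbation solution for a dynamic planar crack moving unsteadily in a model elastic solid}, J. Mech. Phys. Solids 42 (1994), 813--843.

\bibitem{Tataru} D. Tataru, \emph{Strichartz estimates in the hyperbolic space and global existence for the semilinear wave equation}, Trans. Amer. Math. Soc. 353 (2001), 795--807.

\end{thebibliography}

\end{document}
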